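\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[paper=letterpaper,text={160mm,220mm},centering]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}
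\title{Not all knots are ribbon in $\#^n\mathbb{CP}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ohyama showed that every knot can be undone by two full twists. Kasprowski, Powell, Ray, and Teichner showed that every knot is topologically slice in $\#^n\CP$ for $n\geq 2$. We show that for each $n$ some topologically slice knot bounds no smooth ribbon disc, in any homology class, in any simply connected definite $4$-manifold with $b_2\leq n$. Consequently no fixed number of full twists undoes every knot if the twists must all have the same handedness.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A knot is \emph{slice} in a closed oriented $4$-manifold $M$ if it bounds a smoothly embedded disc in $M^\circ\coloneqq M\sm\mathring{B}^4$. Every knot is slice in $S^2\times S^2$ and in $\CP\#\overline{\CP}$~\cite{Norman,Suzuki}, while Yasuhara~\cite{Yasuhara} found a knot which is not slice in $\CP$. For each $n\geq 2$ it is an open problem whether every knot is slice in $\#^n\CP$; see~\cite{MMP,MMRS} for background. Any obstruction must use the smooth structure, since every knot bounds a locally flat disc there~\cite[Corollary~1.15]{KPRT}. The difficulty is that the homology class of the disc is unknown. The available obstructions either apply only to classes which are small compared with the genus of the knot, or require the class to be divisible or characteristic. For example, Sato's theorem on topologically slice knots in definite manifolds~\cite{Sato} excludes only null-homologous discs.

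The problem has a $3$-dimensional counterpart. Ohyama~\cite{Ohyama} proved that any knot can be unknotted by two full twists, each on some collection of strands. A knot which is unknotted by $n$ right-handed full twists bounds a \emph{ribbon} disc in $\#^n\CP$, that is, a disc without local maxima (see Definition~\ref{def:ribbon}). As far as we know, it was open whether two twists of the same handedness always suffice, and whether every knot is ribbon in $\CP\#\CP$. We answer both questions, for any number of twists or summands.

\begin{theorem}\label{thm:main}
For every $n$ there is a topologically slice knot $K$ which is not ribbon in any simply connected definite $4$-manifold, of either sign, with $b_2\leq n$. In particular, $K$ cannot be unknotted by $n$ or fewer full twists of the same handedness.
\end{theorem}

If the sign is fixed, there are much simpler examples.

\begin{theorem}\label{thm:torus}
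Let $M$ be a simply connected positive definite $4$-manifold with $b_2(M)=n$. If the positive torus knot $T_{p-1,p}$ bounds a surface in $M^\circ$ with genus $g$ and $m$ maxima, then
\[
n+g+m\geq \lfloor p^2/4\rfloor-1.
\]
In particular, $T_{3,4}$ is not ribbon in $\CP\#\CP$.
\end{theorem}

Both results rest on the following inequality for closed surfaces. We write homology classes in an orthonormal basis of $H_2(M;\Z)$, which exists by~\cite{Donaldson}.

\begin{theorem}\label{thm:closed}
Let $M$ be a closed, connected, positive definite $4$-manifold with a Morse function $f$ that has no critical points of index one. Let $\Sigma\subseteq M$ be a closed, connected, oriented surface of genus $g$ in the class $(a_1,\dots,a_n)$. Suppose that $\Sigma$ misses the critical points of $f$, and that $f|_\Sigma$ is Morse with $m$ local minima. Then
\[
\sum_{i=1}^n\lfloor a_i^2/4\rfloor\leq n+g+m-1.
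\]
\end{theorem}

When every $a_i$ is even, this holds without the term $m-1$ by work of Rokhlin~\cite{Rokhlin} and Hsiang--Szczarba~\cite{HS}. The new feature is that the class is arbitrary. For instance, a sphere with one local minimum has square at most $5n$. Ballinger~\cite{Ballinger} constructed a sphere of square $20$ in $\#^4\CP$ and conjectured that no sphere there has larger square. Since our bounds involve the number of local extrema, they do not settle the problem for arbitrary slice discs or arbitrary spheres.

The plan of the proof of Theorem~\ref{thm:main} comes from Lidman, Miller, and Ray's work on round handle sliceness~\cite{LMR}. Faced with a disc of unknown framing, they attach a $2$-handle to reach a statement that can be obstructed for all framings at once, and then choose a knot whose Floer invariants are nontrivial with both signs. Here the whole homology class is unknown. We attach $2$-handles to close up the disc, and Theorem~\ref{thm:closed} then bounds its class from above. A knot whose $\Upsilon$-invariant takes both signs excludes the classes that remain.

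To prove Theorem~\ref{thm:closed} we regard $M$ as an orbifold singular along $\Sigma$, as in~\cite{KM}, and study an $SL_2(\R)$ form of the Kapustin--Witten equations~\cite{KW}. These are also Seiberg--Witten equations with two spinors, and in general their solutions can diverge, in the way described by Taubes~\cite{Taubes13,Taubes16}. The main observation of this note is that Witten's deformation~\cite{Witten}, by a Morse function without critical points of index one, prevents this divergence. A Borsuk--Ulam argument, like the one in the proof of Donaldson's theorem in~\cite{BF}, then shows that a certain index is nonpositive.

\section{Definitions}\label{sec:definitions}

Manifolds and surfaces are smooth, compact, connected, and oriented. Knots lie in $\partial M^\circ=S^3$ with the boundary orientation, $U$ is the unknot, and $-K$ is the reversed mirror image of $K$.

\begin{definition}\label{def:ribbon}
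A \emph{height function} on $M^\circ$ is a Morse function $h\colon M^\circ\to[0,1]$ such that $h^{-1}(1)=\partial M^\circ$ is a regular level and every critical point has index at most two. A properly embedded surface $S\subseteq M^\circ$ \emph{has $m$ maxima} if there is a height function $h$ whose critical points miss $S$, and for which $h|_S$ is Morse with $m$ interior local maxima. A knot is \emph{ribbon in $M$} if it bounds a disc in $M^\circ$ with no maxima.
\end{definition}

\begin{remark}
The height function is allowed to depend on the surface. So the definition includes every disc whose exterior has a handle decomposition with handles of index at most two, because such a disc is parallel to the cocore of a $2$-handle added to its exterior.
\end{remark}

Let $c$ be an unknotted circle in the complement of a knot $K$. A \emph{right-handed} (respectively \emph{left-handed}) \emph{full twist} along $c$ replaces $K$ by its image under $(-1)$-surgery (respectively $(+1)$-surgery) on $c$. The \emph{linking number} of the twist is $|\mathrm{lk}(c,K)|$. Changing a positive crossing to a negative one can be achieved by a left-handed twist with linking number $2$, and also by a right-handed twist with linking number $0$.

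\begin{remark}\label{rem:twist}
Suppose that $K$ is obtained from $U$ by a sequence of left-handed twists with linking numbers $b_1,\dots,b_j$. Start with the standard disc in $B^4$, attach a $(+1)$-framed $2$-handle along each twisting circle in turn, and extend the disc by collars. We obtain a disc in $(\#^j\CP)^\circ$ with boundary $K$ and class $(\pm b_1,\dots,\pm b_j)$. The height function of this handle decomposition has just one critical point on the disc, a minimum. Hence a knot which is unknotted by $j$ twists of the same handedness is ribbon in $\#^j\CP$ or in $\#^j\overline{\CP}$.
\end{remark}

Let $\Sigma\subseteq M$ be a closed surface, and identify a tubular neighbourhood of $\Sigma$ with its normal bundle $\nu$, viewed as a complex line bundle. Let $\Orb=\Orb(M,\Sigma)$ be the orbifold with underlying space $M$ and isotropy group $\Z/2$ along $\Sigma$. Its charts near $\Sigma$ are the total spaces of local square roots of $\nu$. They map to $M$ by $(u,w)\mapsto(u,w^2)$, where $(u,w)\in\R^2\times\C$. Functions, forms, metrics, and connections on $\Orb$ are required to be smooth and equivariant in the charts, and a function is \emph{Morse} if it is Morse in the charts. Sobolev embeddings, elliptic estimates, and Hodge theory hold as on a closed manifold, and the de~Rham cohomology ring of $\Orb$ is $H^*(M;\R)$.

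The pullbacks of the local square roots of $\nu$ form an orbifold line bundle near $\Sigma$. The tautological section trivialises it away from $\Sigma$, so it extends to a line bundle $\Lambda\to\Orb$. The isotropy groups act on $\Lambda$ by $-1$, and $c_1(\Lambda)$ is Poincar\'e dual to $\frac12[\Sigma]$.

For a Hermitian line bundle $L\to\Orb$ with a unitary connection $A$, let $\ind(L)$ be the complex index of the elliptic operator
\[
d_A^*\oplus d_A^+\colon\Omega^1(L)\longrightarrow\Omega^0(L)\oplus\Omega^+(L).
\]
Superscripts $+$ and $-$ denote self-dual and anti-self-dual parts, and $\|\cdot\|$ is the $L^2$ norm.

\section{Proofs}\label{sec:proofs}

\begin{proposition}\label{prop:index}
Let $M$ be simply connected and positive definite. If $\Orb=\Orb(M,\Sigma)$ has a Morse function $f$ with no critical points of index one, then $\ind(L)\leq 0$ for every line bundle $L\to\Orb$.
\end{proposition}

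\begin{proof}
By the equivariant Morse lemma, there are disjoint charts around the critical points in which $f$ is a constant plus $\frac12\sum\pm y_i^2$ and the isotropy group acts orthogonally. Fix a metric on $\Orb$ which is Euclidean in these charts. For $r>0$ put $\rho\coloneqq e^{-2rf}$.

\textbf{Step 1: a weighted inequality.} We claim that if $r$ is large enough, then
\begin{equation}\label{eq:weighted}
\int\Big(|\nabla_A\alpha|^2+(\Ric+2r\Hess f)(\alpha,\bar\alpha)\Big)\rho\;\geq\;\int|\alpha|^2\rho
\end{equation}
for every unitary connection $A$ on $L$ and every $\alpha\in\Omega^1(L)$.

Let $Z$ be the vector field equal to $\beta(|y|)\sum y_i\partial_{y_i}$ in each Morse chart and zero elsewhere. Here $\beta$ is a cutoff function with values in $[0,1]$ which equals $1$ near $0$. Let $v$ be a Lipschitz function. Expanding $\int|\nabla v+rv(Z-\nabla f)|^2\rho\geq0$ and integrating the cross term by parts gives
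\[
\int|\nabla v|^2\rho\;\geq\;\int\Big(r^2\big(|\nabla f|^2-|Z|^2\big)+r\dv(Z-\nabla f)\Big)v^2\rho .
\]
Take $v=|\alpha|$, so that $|\nabla v|\leq|\nabla_A\alpha|$ by Kato's inequality. Let $\lambda$ be the least eigenvalue of $\Hess f$, a continuous function, and choose $C_0$ with $\Ric\geq -C_0$. Then the left side of \eqref{eq:weighted} is at least
\[
\int\big(r^2P_2+rP_1-C_0\big)|\alpha|^2\rho,\qquad P_2\coloneqq|\nabla f|^2-|Z|^2,\quad P_1\coloneqq\dv(Z-\nabla f)+2\lambda .
\]
The function $P_2$ is nonnegative, and vanishes only at the points of the Morse charts where $\beta=1$. At such a point $d\beta=0$, so $\dv(Z-\nabla f)=2k$, where $k$ is the index of the critical point. Thus $P_1=2$ there if $k=0$, and $P_1=2k-2$ if $k\geq1$. Since $k\neq1$, we have $P_1\geq2$ wherever $P_2=0$. By compactness $rP_2+P_1\geq1$ everywhere once $r$ is large, and if also $r\geq C_0+1$ then \eqref{eq:weighted} follows. Fix such an $r$.

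\textbf{Step 2: the equations.} For a unitary connection $A$ and $\alpha\in\Omega^1(L)$, define
\[
\omega_A\coloneqq iF_A,\qquad q(\alpha)\coloneqq-i\,\alpha\wedge\bar\alpha,\qquad
\delta_A\alpha\coloneqq\rho^{-1}d_A^*(\rho\alpha)=d_A^*\alpha+2r\,\iota_{\nabla f}\alpha .
\]
Both $\omega_A$ and $q(\alpha)$ are real $2$-forms, and $q(\alpha)\wedge q(\alpha)=0$. Stokes' theorem applied to $\alpha\wedge\overline{d_A\alpha}$ gives
\begin{equation}\label{eq:stokes}
\|d_A^+\alpha\|^2-\|d_A^-\alpha\|^2=-\int\omega_A\wedge q(\alpha).
\end{equation}
We also have the Bochner formula for the weight $\rho$, in which $\Ric$ is replaced by the Bakry--\'Emery tensor~\cite{BE}:
\begin{equation}\label{eq:bochner}
\int\big(|d_A\alpha|^2+|\delta_A\alpha|^2\big)\rho=\int\Big(|\nabla_A\alpha|^2+(\Ric+2r\Hess f)(\alpha,\bar\alpha)+\langle\omega_A,q(\alpha)\rangle\Big)\rho .
\end{equation}
The last term is the usual curvature term $\sum_{j,k}(F_A)_{jk}\alpha_j\bar\alpha_k$.

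Let $A_0$ be a connection with harmonic curvature. Since $M$ is positive definite, $\omega_{A_0}^-=0$. Since also $b_1(M)=0$, the operator $d^-$ is an isomorphism from coclosed real $1$-forms to anti-self-dual real $2$-forms. Given $\alpha$, let $\xi(\alpha)$ be the coclosed $1$-form with $d^-\xi(\alpha)=q(\alpha)^-$, and put $A(\alpha)\coloneqq A_0-i\xi(\alpha)$. Then $A=A(\alpha)$ satisfies
\begin{equation}\label{eq:curvature}
\omega_A^-=q(\alpha)^-.
\end{equation}
Call $\alpha\in L^2_3$ a \emph{solution} if, for $A=A(\alpha)$,
\begin{equation}\label{eq:system}
\delta_A\alpha=0\qquad\text{and}\qquad d_A^+\alpha=0 .
\end{equation}
We can write \eqref{eq:system} as $\mathcal{D}\alpha+\mathcal{N}(\alpha)=0$. Here $\mathcal{D}=\delta_{A_0}\oplus d^+_{A_0}\colon L^2_3\to L^2_2$ is Fredholm of complex index $\ind(L)$, and $\mathcal{N}(\alpha)$ is a pointwise bilinear expression in $\xi(\alpha)$ and $\alpha$. The map $\mathcal{N}$ is odd. It is continuous and compact as a map $L^2_3\to L^2_2$, because $L^2_3$ is an algebra. Solutions are smooth, by elliptic regularity.

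\textbf{Step 3: the solutions are bounded in $L^2$.} Let $\alpha$ be a solution, and abbreviate $\omega=\omega_A$ and $q=q(\alpha)$. By \eqref{eq:stokes} and \eqref{eq:system} we have $\int\omega\wedge q=\|d_A\alpha\|^2$. By \eqref{eq:curvature} the form $\omega-q$ is self-dual, so
\[
\|\omega-q\|^2=\int(\omega-q)\wedge(\omega-q)=\int\omega\wedge\omega-2\int\omega\wedge q .
\]
This gives the energy identity
\begin{equation}\label{eq:energy}
\|\omega-q\|^2+2\|d_A\alpha\|^2=4\pi^2c_1(L)^2 .
\end{equation}
Pointwise, $-\langle\omega,q\rangle\leq\frac14|\omega-q|^2$. Combining this with \eqref{eq:weighted}, \eqref{eq:bochner}, and \eqref{eq:energy}, we obtain
\[
\int|\alpha|^2\rho\;\leq\;\int\Big(|d_A\alpha|^2+\tfrac14|\omega-q|^2\Big)\rho\;\leq\;2\pi^2c_1(L)^2\max\rho .
\]

\textbf{Step 4: the solutions are bounded in $L^2_3$.} Adding \eqref{eq:stokes} to the case $r=0$ of \eqref{eq:bochner} gives, for all $A$ and $\alpha$,
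\[
\|d_A^*\alpha\|^2+2\|d_A^+\alpha\|^2=\|\nabla_A\alpha\|^2+\int\Big(\Ric(\alpha,\bar\alpha)+2\langle\omega_A^-,q(\alpha)^-\rangle\Big).
\]
A complex linear operator is determined by its quadratic form. Hence we have the pointwise identity
\[
\re\big\langle(d_Ad_A^*+2d_A^*d_A^+)\alpha,\alpha\big\rangle=\tfrac12d^*d|\alpha|^2+|\nabla_A\alpha|^2+\Ric(\alpha,\bar\alpha)+2\langle\omega_A^-,q(\alpha)^-\rangle .
\]
Now let $\alpha$ be a solution, and write $C$ for constants independent of $\alpha$. The last term on the right is nonnegative by \eqref{eq:curvature}. By \eqref{eq:system}, the left side equals $-2r\re\langle d_A(\iota_{\nabla f}\alpha),\alpha\rangle$, which is at most $|\nabla_A\alpha|^2+C|\alpha|^2$. So $d^*d|\alpha|^2\leq C|\alpha|^2$. The mean value inequality for subsolutions~\cite[Theorem~9.20]{GT}, applied in finitely many charts, gives $\sup|\alpha|^2\leq C\|\alpha\|^2$. By Step~3, $\alpha$ is bounded in $L^\infty$.

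It follows that $\xi(\alpha)$ is bounded in $L^8_1\subseteq L^\infty$. Then $\mathcal{D}\alpha=-\mathcal{N}(\alpha)$ is bounded in $L^\infty$, and $\alpha$ is bounded in $L^8_1$. The spaces $L^8_k$ are algebras for $k\geq1$, so two more applications of the elliptic estimates bound $\alpha$ in $L^8_3\subseteq L^2_3$.

\textbf{Step 5: the Borsuk--Ulam argument.} Suppose that $\ind(L)>0$. Choose a finite rank operator $\mathcal{K}$ such that $\mathcal{D}+\mathcal{K}$ is surjective. Its kernel $E$ is finite dimensional and nonzero. Let $\mathcal{G}\colon L^2_2\to E^\perp$ be the inverse of $(\mathcal{D}+\mathcal{K})|_{E^\perp}$, and consider
\[
\Psi\coloneqq\mathcal{G}\circ(\mathcal{D}+\mathcal{N})=\mathrm{id}-\mathrm{pr}_E-\mathcal{G}\mathcal{K}+\mathcal{G}\mathcal{N}\colon L^2_3\longrightarrow L^2_3 .
\]
This is an odd compact perturbation of the identity, and its zeros are the solutions. By Step~4 it has no zeros on a sufficiently large sphere about the origin. Borsuk's theorem~\cite[\S8]{Deimling} says that the Leray--Schauder degree of such a map on the enclosed ball is odd. Hence the image of $\Psi$ contains a neighbourhood of $0$. This is impossible, since the image lies in the proper subspace $E^\perp$.
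\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
As $f$ has no critical points of index one, it has a unique local minimum and $M$ is simply connected.

We first reduce to the case $m=1$. After a small perturbation, the descending gradient flow lines from the local minima of $f|_\Sigma$ are disjoint, do not meet $\Sigma$ again, and converge to the minimum of $f$. Push the local minima down these lines. After this isotopy there is a sublevel set $B\cong B^4$ which meets $\Sigma$ in $m$ standard discs, and $f|_\Sigma$ has no local minima outside $B$. Replace these discs by the standard connected planar surface with the same oriented boundary, which has one minimum and $m-1$ saddles. The homology class is unchanged, the genus becomes $g+m-1$, and only one local minimum remains. So assume that $m=1$ and that $B\cap\Sigma$ is one standard disc.

Next we find a suitable Morse function on $\Orb=\Orb(M,\Sigma)$. In a chart near $\Sigma$ we have
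\[
f(u,w^2)=f(u,0)+\re\big(c(u)w^2\big)+O(|w|^4),
\]
where $c(u)\in\C$ is the normal derivative of $f$. The critical points with $w=0$ are those of $f|_\Sigma$, and $c\neq0$ at each of them because $df\neq0$ along $\Sigma$. So $f$ is Morse on $\Orb$, and a critical point of $f|_\Sigma$ of index $k$ has index $k+1$ on $\Orb$. In particular there are no critical points of index one outside $B$. The part of $\Orb$ over $B$ is the quotient of a $4$-ball by the linear involution $(u,w)\mapsto(u,-w)$. There we replace $f$ by a radial function with a single critical point, a nondegenerate minimum. Proposition~\ref{prop:index} now shows that $\ind(L)\leq0$ for all $L$.

It remains to compute the index. Let the isotropy groups act on $L$ by $\epsilon=\pm1$. The index of $d_A^*\oplus d_A^+$ is $-\frac12$ times the sum of the indices of the twisted de~Rham and signature operators. The fixed point contributions of the involution to these two operators are $\epsilon\chi(\Sigma)$ and $\frac\epsilon2\,\Sigma\cdot\Sigma$, and Kawasaki's index theorem~\cite{Kawasaki} counts them with weight $\frac12$. Therefore
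\[
\ind(L)=I-c_1(L)^2-\frac{\epsilon}{4}\Big(\chi(\Sigma)+\frac12\,\Sigma\cdot\Sigma\Big),
\]
where $I$ is a curvature integral that does not depend on $L$. For the trivial bundle, Hodge theory gives the index $-1-n$, and this determines $I$. Given $x\in H_2(M;\Z)$, let $L_x\to M$ be the line bundle with $c_1$ dual to $x$. Then
\[
\ind(L_x\otimes\Lambda^{-1})=-1-n-\Big(x-\frac12\Sigma\Big)^2+\frac12\chi(\Sigma)+\frac14\,\Sigma\cdot\Sigma=x\cdot\Sigma-x\cdot x-n-g .
\]
Choose $x=(\lfloor a_1/2\rfloor,\dots,\lfloor a_n/2\rfloor)$. Then $x\cdot\Sigma-x\cdot x=\sum\lfloor a_i^2/4\rfloor$, and the theorem follows.
\end{proof}

\begin{proposition}\label{prop:knot}
Let $K$ be a knot which is unknotted by a sequence of left-handed twists with linking numbers $b_1,\dots,b_j$. Let $M$ be simply connected and positive definite. If $K$ bounds a surface $S\subseteq M^\circ$ in the class $(a_1,\dots,a_n)$, with genus $g$ and $m$ maxima, then
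\[
\sum_{i=1}^n\lfloor a_i^2/4\rfloor+\sum_{i=1}^j\big(\lfloor b_i^2/4\rfloor-1\big)\leq n+g+m .
\]
\end{proposition}

\begin{proof}
Reversing the sequence of twists and taking mirror images, we see that $-K$ is obtained from $U$ by left-handed twists with the same linking numbers. Let $D\subseteq(\#^j\CP)^\circ$ be the disc for $-K$ from Remark~\ref{rem:twist}, with its height function $h_0$. Let $h$ be a height function on $M^\circ$ for which $S$ has $m$ maxima.

The union $\Sigma=D\cup S$ is a closed surface of genus $g$ in the positive definite manifold $(\#^j\CP)\#M$. Up to signs and order, the coefficients of its class are the $a_i$ and the $b_i$. The functions $h_0$ and $2-h$ fit together to give a Morse function $f$. Its critical points have index $0$ or $2$ on the first piece, and index at least $2$ on the second. The restriction $f|_\Sigma$ has one local minimum on $D$ and $m$ on $S$. Now apply Theorem~\ref{thm:closed}, with $n+j$ in place of $n$ and $m+1$ in place of $m$.
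\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
The knot $T_{p-1,p}$ is the closure of the $p$-braid $(\sigma_1\cdots\sigma_{p-1})^{p-1}$. A left-handed twist along the braid axis turns it into the closure of $(\sigma_1\cdots\sigma_{p-1})^{-1}$, which is unknotted. Apply Proposition~\ref{prop:knot} with $j=1$ and $b_1=p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the concordance homomorphisms $\tau$ and $\Upsilon$ of~\cite{OStau,OSS}, and the invariant $V_0(J)=-\frac12d(S^3_{+1}(J))$ of~\cite{OSd,NiWu}. For a knot $J$ of Seifert genus $g(J)$, and for $0\leq t\leq1$, the following hold.
\begin{enumerate}[(a)]
\item $\Upsilon_J(t)=-\tau(J)\,t$ whenever $t\,g(J)\leq1$. Indeed, by~\cite{OSS} the slopes of $\Upsilon_J$ are at most $g(J)$ in absolute value, the initial slope is $-\tau(J)$, and a jump in slope at $t$ is an integer multiple of $2/t$.
\item $\Upsilon_J(t)\geq-2V_0(J)$. This follows from the description of $\Upsilon$ in~\cite{Livingston}, since the generator of $H_0(\mathit{CFK}^\infty(J))$ has a representative supported where both filtrations are at most $V_0(J)$.
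\item If $M$ is simply connected and positive definite, and $J$ bounds a surface of genus $g$ in $M^\circ$ in the class $(a_1,\dots,a_n)$, then
\[
\Upsilon_J(t)\leq t\Big(g+\sum_{i=1}^n\frac{a_i^2-|a_i|}{2}\Big).
\]
This is~\cite[Theorem~1.1]{Zemke} for the mirror image, evaluated on a characteristic vector with entries $\pm1$.
\end{enumerate}

Let $Q$ be the Mazur pattern, with the chirality used in~\cite{Levine}. It has winding number one, satisfies $Q(U)=U$, and becomes the core of the solid torus after one crossing change. Moreover $g(Q(J))\leq g(J)+1$, and $\tau(Q(J))=\tau(J)+1$ whenever $\tau(J)>0$; see~\cite{Ray} and~\cite[Theorem~1.4]{Levine}. Let $J_1=\Wh^+(T_{2,3})$ be the positive untwisted Whitehead double of the right-handed trefoil, for which $\tau(J_1)=g(J_1)=1$ by~\cite{Hedden}. Define $J_{k+1}=Q(J_k)$. Then
\[
\tau(J_k)=k,\qquad g(J_k)\leq k,\qquad V_0(J_k)\leq1 .
\]
For the last inequality, the $0$-surgeries on the $J_k$ are all homology cobordant by~\cite[Theorem~2.1]{CFHH}. Since $d_{1/2}(S^3_0(J))=\frac12-2V_0(J)$ is invariant under homology cobordism~\cite{OSd}, we get $V_0(J_k)=V_0(J_1)\leq g(J_1)$.

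We can unknot $J_k$ in two ways. First, there is a sequence of $k$ crossing changes $J_k\to J_{k-1}\to\dots\to J_1\to U$. Each lowers $\tau$, so each changes a positive crossing to a negative one~\cite{OStau}. Thus $J_k$ is unknotted by $k$ left-handed twists with linking number $2$. Second, $J_1$ is unknotted by one right-handed twist with linking number $0$. This twist preserves the $0$-framing of $J_1$, so it takes $J_k=Q^{k-1}(J_1)$ to $Q^{k-1}(U)=U$. Taking mirror images, $-J_k$ is unknotted by one left-handed twist with linking number $0$.

Now let
\[
K\coloneqq J_{4k}\,\#\,({-J_k})\,\#\,({-J_k})\,\#\,({-J_k}) .
\]
This knot has Alexander polynomial one, so it is topologically slice~\cite{FQ}. Let $M$ be simply connected and definite with $b_2(M)\leq n$, and suppose that $K$ bounds a surface in $M^\circ$ with genus $g$ and $m$ maxima. There are two cases.

\textbf{Case 1: $M$ is positive definite.} Put $J=K$ and $t=1/k$. By (a) and (b),
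\[
\Upsilon_J(t)=\Upsilon_{J_{4k}}(t)-3\Upsilon_{J_k}(t)\geq-2+3=kt .
\]

\textbf{Case 2: $M$ is negative definite.} Reverse the orientation of $M$, and put $J=-K$ and $t=1/(4k)$. By (a),
\[
\Upsilon_J(t)=4kt-3kt=kt .
\]

In both cases $J$ bounds a surface with genus $g$ and $m$ maxima in a positive definite manifold, in some class $(a_i)$. Also $J$ is unknotted by left-handed twists, of which at most three have linking number $0$ and the rest have linking number $2$. So Proposition~\ref{prop:knot} gives
\[
\sum\lfloor a_i^2/4\rfloor\leq n+g+m+3 .
\]
Every integer $a$ satisfies $\frac12(a^2-|a|)\leq2\lfloor a^2/4\rfloor$. Since $\Upsilon_J(t)\geq kt$, property (c) yields
\begin{equation}\label{eq:final}
k\leq2n+3g+2m+6 .
\end{equation}
For $k=2n+7$ this rules out $g=m=0$, so $K$ is not ribbon in $M$. The statement about twists follows from Remark~\ref{rem:twist}.
\end{proof}

Theorem~\ref{thm:torus} is sharp for $T_{3,4}$, which has unknotting number three and hence is ribbon in $\#^3\CP$. The inequality \eqref{eq:final} also shows that, for fixed $n$ and large $k$, any slice disc for $K$ in $\#^n\CP$ has many maxima. Thus for each $n\geq2$, either some knot is not slice in $\#^n\CP$, or the slice-ribbon conjecture fails in $\#^n\CP$ by an arbitrarily large margin. A positive answer to the following question would establish the first alternative, and would prove Ballinger's conjecture.

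\begin{question}
Does Theorem~\ref{thm:closed} remain true without the term $m-1$?
\end{question}

The Morse function entered the analysis only through the inequality \eqref{eq:weighted}. Doing without it would seem to require understanding the $\Z/2$ harmonic $1$-forms that arise as limits of divergent solutions.

\end{document}
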